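\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}

\title{Explicit Lossless Expanders with Polynomially Small Loss}
\author{Claude}
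\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We construct explicit $d$-regular graphs in which every small set $S$ has $(d-O(d^{2/3}))|S|$ neighbors. Thus degree $O(1/\eps^3)$ suffices for $(1-\eps)$-vertex expansion, where the construction of Hsieh, Lubotzky, Mohanty, Reiner, and Zhang needs degree exponential in $1/\eps^2$. The same degree bound gives two-sided lossless expanders of any constant imbalance. At a polylogarithmic cost in the degree, expansion persists up to the optimal set size $\Theta(\eps n/d)$. With degree quasipolynomial in $1/\eps$, we obtain bipartite graphs in which sets of \emph{every} size expand within a factor $1-\eps$ of the best possible. Finally, we construct explicit $d$-regular graphs whose small sets induce average degree $O(d^{1/3})$, below the spectral bound $\sqrt d$.

The graphs are obtained by placing constant-sized random matchings on the faces of a Kaufman--Oppenheim coset complex. The proofs are elementary and do not use Ramanujan graphs.
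\end{abstract}

\tableofcontents
\newpage

%=====================================================================
\section{Introduction}

This paper gives explicit lossless vertex expanders whose loss is polynomially small in the degree. Write $N(S)$ for the set of neighbors of a vertex set $S$. A family of $d$-regular graphs has \emph{$(1-\eps)$-vertex expansion} if $|N(S)|\ge(1-\eps)d|S|$ for all sets $S$ up to some constant density. Hsieh, Lubotzky, Mohanty, Reiner, and Zhang \cite{HLMRZ25} constructed the first explicit families with $\eps\to0$ as $d\to\infty$. Their parameters are far from those of random graphs. The degree is $2^{\Omega(1/\eps^2)}$ instead of $O(1/\eps)$, and the density of the sets covered is well below the natural limit $\Theta(\eps/d)$.

Our main result improves the degree exponentially and attains the limit on the set size.

\begin{mtheorem}[Polynomially small loss]\label{thm:intro-main}
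There is an absolute constant $C$ such that for every $d\ge 9$ there is an explicit infinite family of $d$-regular bipartite graphs with the following property. If the graph has $n$ vertices on each side and $S$ is a subset of either side, then
\begin{enumerate}[label=(\alph*)]
\item $|N(S)|\ge (d-Cd^{2/3})\,|S|$, provided that $|S|\le n/d^2$;
\item $\displaystyle |N(S)|\ge\Big(1-\frac{C\log d}{d^{1/3}}-\frac{Cd|S|}{n}\Big)\,d|S|$.
\end{enumerate}
\end{mtheorem}

The two sides have disjoint neighborhoods, so small sets that meet both sides expand equally well. By (a), degree $O(\eps^{-3})$ gives $(1-\eps)$-vertex expansion. By (b), degree $O(\eps^{-3}\log^3(1/\eps))$ gives it for all sets of size up to $\Omega(\eps n/d)$.

We prove this for $(d_L,d_R)$-biregular graphs with arbitrary degrees; see Theorem~\ref{thm:main}. In particular, explicit two-sided $(1-\eps)$-vertex expanders exist for \emph{every} pair $d_L,d_R\ge C/\eps^3$, whatever the ratio between the two. As in \cite{HLMRZ25}, the graphs carry a free action of a group of linear size, so they can be used in the quantum codes of Lin and M.\ Hsieh \cite{LH22}; see Appendix~\ref{app:action}.

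With a somewhat larger degree, we can drop the assumption that $S$ is small and still match the optimal bound.

\begin{mtheorem}[Optimal expansion at all sizes]\label{thm:intro-profile}
There is an absolute constant $C$ such that for all $\eps\in(0,\frac12]$ and $d\ge\exp(C\log^2(1/\eps))$, there is an explicit infinite family of $d$-regular bipartite graphs, with $n$ vertices on each side, in which every subset $S$ of either side satisfies
\[
|N(S)|\ge(1-\eps)\big(1-e^{-d|S|/n}\big)\,n .
\]
\end{mtheorem}

In no $d$-regular bipartite graph, and for no set size, can the factor $1-\eps$ be raised above $1+2/d+o(1)$ (Remark~\ref{rem:optimal}).

The authors of \cite{HLMRZ25} also ask for explicit \emph{edge} expanders that beat the spectral method, under which small sets may induce average degree about $\sqrt d$. A change of parameters in our construction provides them.

\begin{mtheorem}[Edge expansion beyond the spectral bound]\label{thm:intro-edge}
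For every $d\ge16$ there is an explicit infinite family of $d$-regular graphs on $2n$ vertices in which every set $U$ of at most $n/d^4$ vertices spans $O(d^{1/3})\,|U|$ edges. Equivalently, $(d-O(d^{1/3}))\,|U|$ edges leave $U$.
\end{mtheorem}

\subsection{History of explicit vertex and edge expanders}

Interest in lossless expansion goes back at least to the expander codes of Sipser and Spielman \cite{SS96}. See \cite{CRVW02,HLMRZ25} for accounts of its applications.

\parhead{The spectral method.}
Kahale \cite{Kah95} showed that small sets in Ramanujan graphs expand by a factor of about $d/2$ and induce average degree at most about $1+\sqrt{d-1}$. Neither bound can be improved from the spectrum alone \cite{Kah95,KK22}. We know of no earlier explicit construction that improves the exponent in the second bound for all sets up to linear size.

\parhead{One-sided expanders.}
Capalbo, Reingold, Vadhan, and Wigderson \cite{CRVW02} constructed bipartite graphs that are lossless from one side. For constant imbalance, their graphs have degree $\widetilde O(\eps^{-3})$ and expand up to the optimal set size. Golowich \cite{Gol24} and, independently, Cohen, Roth, and Ta-Shma \cite{CRT23} found a simpler construction. It has degree $\widetilde O(\eps^{-2})$ but covers smaller sets; see the comparison in \cite{Gol24}. Theorem~\ref{thm:intro-main}(b) matches the parameters of \cite{CRVW02}, up to a logarithmic factor in the degree, on both sides at once.

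\parhead{Two-sided expanders.}
Building on Alon and Capalbo \cite{AC02}, J.\ Hsieh, McKenzie, Mohanty, and Paredes \cite{HMMP24} introduced the tripartite line product and obtained two-sided unique-neighbor expanders. Applying this product to Ramanujan simplicial complexes gave expansion $(3/5-o(1))d$ \cite{HLMOZ25}, and applying it to Ramanujan cubical complexes gave lossless expansion \cite{HLMRZ25}. The cubical complexes have dimension at least $16/\eps^2$, and the degree of the final graph is exponential in this dimension.

Later work has added features to that construction. Aharon-Holzman, Ilan, Reiner, and Ta-Shma \cite{AIRT26} give a strongly explicit version with a full-rank adjacency matrix, and Wills, Lin, Zhang, and M.\ Hsieh \cite{WLZH26} adapt it to linear-time encodable quantum codes. In other directions, \cite{HMZ26} constructs collections of graphs that are lossless on average, and \cite{CGRZ26} treats polynomial imbalance with growing degrees. To our knowledge, no polynomial relation between $d$ and $\eps$ was known for explicit constant-degree two-sided lossless expanders.

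\subsection{Coset complexes}

We use the coset complexes of Kaufman and Oppenheim \cite{KO18}. The top faces of such a complex are the elements of $\Gamma=\SL_r(\F_p[x]/(x^m))$, and each top face has $r$ vertices, which we regard as its $r$ \emph{coordinates}. Two features matter.
\begin{enumerate}[label=(\arabic*)]
\item Fixing one coordinate leaves only boundedly many top faces as $m\to\infty$.
\item For large $p$, the coordinates are nearly independent in a spectral sense, even after conditioning on some of them. This is the $\eps$-product property of \cite{DD19,GLL22}.
\end{enumerate}

We fix $k$ \emph{types} and a number $t<k$, take $r=\binom kt$, and index the coordinates by the $t$-element sets $J$ of types. A \emph{cloud of type $a$} is a maximal set of top faces that agree in all coordinates $J\ni a$. Any $t$ types share a coordinate, so by (1) their clouds fit together into pieces of bounded size, which we call \emph{links}. On the other hand, each coordinate is used by only $t$ types, so by (2) a sparse set cannot be concentrated in clouds of many types.

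\subsection{Our construction}

Our graph is a lift of a complete bipartite graph, with each vertex replaced by a copy of $\Gamma\times[B]$ for a large constant $B$. Every edge of the complete bipartite graph is given a type. An edge of type $a$ lifts to a union of constant-sized perfect matchings, one over each cloud of type $a$. We call these matchings \emph{gadgets}.

This follows the pattern of the tripartite line product \cite{HMMP24}, with the clouds as middle vertices. High-dimensional expanders were used as base objects in \cite{CRT23,Gol24,HLMOZ25}. We make two changes. First, the middle vertices are overlapping faces of the complex, which is what produces bounded links. Second, the gadgets are not copies of a single graph. We choose them independently at random on one fixed quotient of the complex and then pull them back. The edges of any $t$ types therefore form a disjoint union of constant-sized graphs, and inside each of these all gadgets are independent.

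\subsection{Overview of the analysis}

Consider Theorem~\ref{thm:intro-main}(a), where $t=2$ and each vertex has about $d/k$ edges of each type. As in \cite{Gol24,HMMP24,HLMRZ25}, we discard the \emph{heavy} gadgets, where $S$ is too dense, and count collisions among the remaining ones.

\parhead{Heavy gadgets.}
If the coordinates were independent, Shearer's inequality \cite{CGFS86} would bound the total concentration of $S$ over all $k$ types. (A three-variable case of that inequality is used in \cite{HLMRZ25} to count subcubes.) We prove a version for coset complexes whose error is proportional to $|S|$, however small $S$ is. It shows that an average vertex of $S$ meets heavy gadgets of only $O(1)$ types. Discarding them costs $O(d/k)$ edges per vertex.

\parhead{Collisions.}
A collision between an edge of type $a$ and an edge of type $b$ takes place inside one $\{a,b\}$-link. Since links have constant size, a union bound is available. It gives $O(1)$ collisions per vertex for each pair of types, and so $O(k^2)$ in all. This replaces the spectral bound on collisions in \cite{HLMOZ25,HLMRZ25}, which tied the degree of the graph to the degree of the complex. Here the complex may have enormous degree at no cost to $d$. The total loss per vertex is $O(d/k+k^2)$, and we take $k\approx d^{1/3}$.

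\parhead{Large sets and edge expansion.}
For Theorem~\ref{thm:intro-profile} we take $t\approx\log(1/\eps)$, which lets us estimate the first $t$ levels of the inclusion--exclusion formula for $|N(S)|$. For Theorem~\ref{thm:intro-edge} we take $k=d$ and $t\approx d^{1/3}$, and let the type of an edge depend only on its right endpoint.

\subsection{Discussion and future directions}

\parhead{The optimal degree.}
Small sets in random $d$-regular graphs expand by a factor $d-O(1)$ and induce average degree $2+o(1)$. We do not reach these bounds, and the ultra-lossless expanders asked for in \cite{HLMRZ25} remain open. The exponent $2/3$ is tight for the graphs of Theorem~\ref{thm:intro-main}: the left side of a link sends $\Omega(d^{2/3})$ edges per vertex into a set of its own size. Making the links sparser increases their number, and our analysis pays for each link through a vertex separately.

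\parhead{Other parameters.}
We do not know whether Theorem~\ref{thm:intro-profile} can be achieved with $d=\mathrm{poly}(1/\eps)$. Also, the smallest member of each of our families is very large in terms of $d$, so the construction is not suited to degrees that grow quickly with $n$.

%=====================================================================
\section{Construction of the expanders}\label{sec:construction}

All graphs are simple, logarithms are natural, and $C$ denotes an absolute constant. For a $(d_L,d_R)$-biregular graph on $L\sqcup R$ and a set $S\subseteq L$, we write
\[
d=\min\{d_L,d_R\},\qquad \Delta=\max\{d_L,d_R\},\qquad \gamma=\gamma(S)=\frac{d_L|S|}{|R|}.
\]
A family with fixed degrees is \emph{explicit} if a deterministic algorithm, given $n$, outputs a member with $\Theta(n)$ vertices in time $\mathrm{poly}(n)$. The constants in this definition may depend on the parameters of the family. In our families the neighbors of a given vertex can also be computed in time $\mathrm{polylog}(n)$.

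\begin{theorem}\label{thm:main}
For all $d_L,d_R\ge9$ there is an explicit family of $(d_L,d_R)$-biregular graphs in which every $S\subseteq L$ satisfies
\begin{enumerate}[label=(\alph*)]
\item $|N(S)|\ge(1-Cd^{-1/3})\,d_L|S|$, provided that $\gamma\le1/\Delta$;
\item $|N(S)|\ge(1-Cd^{-1/3}\log\Delta-C\gamma)\,d_L|S|$.
\end{enumerate}
The same bounds hold with $L$ and $R$ exchanged.
\end{theorem}

\begin{theorem}\label{thm:profile}
Let $\eps\in(0,\frac12]$, and let $d_L,d_R\ge3$ satisfy $d\ge(\eps^{-1}\log\Delta)^{C\log(1/\eps)}$. There is an explicit family of $(d_L,d_R)$-biregular graphs in which every $S\subseteq L$ satisfies
\[
|N(S)|\ge(1-\eps)(1-e^{-\gamma})\,|R|.
\]
The same bound holds with $L$ and $R$ exchanged.
\end{theorem}

\begin{theorem}\label{thm:edge}
For every $d\ge16$ there is an explicit family of $d$-regular bipartite graphs such that, for all $S\subseteq L$ with $|S|\le|L|/d^4$ and all $T\subseteq R$, at most $Cd^{1/3}(|S|+|T|)$ edges join $S$ to $T$.
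\end{theorem}

These imply the three theorems of the introduction. For Theorem~\ref{thm:intro-profile}, note that when $\Delta=d$ the hypothesis of Theorem~\ref{thm:profile} follows from $\log d\ge C'\log^2(1/\eps)$ for a large constant $C'$, because $\log\log d\le\sqrt{\log d}$.

\begin{remark}\label{rem:optimal}
Take any $(d_L,d_R)$-biregular graph and a uniformly random $S\subseteq L$ of size $s$. Put $\gamma'=d_Rs/(|L|-d_R)$, which is $(1+o(1))\gamma$ as $|L|\to\infty$. A right vertex is missed by $N(S)$ with probability at least $\max\{0,1-\gamma'/d_R\}^{d_R}\ge e^{-\gamma'}(1-\gamma'^2/d_R)$. Since $\gamma'^2\le2(e^{\gamma'}-1)$, some set of size $s$ has
\[
|N(S)|\le(1+2/d_R+o(1))(1-e^{-\gamma})\,|R|.
\]
So Theorem~\ref{thm:profile} is asymptotically optimal at every size. Moreover, when $\eps$ is small and $d_R\ge1/\eps$, expansion by a factor $(1-\eps)d_L$ cannot continue beyond $\gamma=O(\eps)$.
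\end{remark}

\subsection{Base and gadget constructions}

We state the properties of the two ingredients here, and prove them in Sections~\ref{sec:gadgets} and~\ref{sec:base}.

\parhead{Notation and parameters.}
Fix integers $2\le t<k$ and degrees $d_L,d_R\ge2$, and set $\theta=\Delta^{-3}$. The \emph{types} are the elements of $\Z_k$, and $J$ always denotes a set of exactly $t$ types. Expectations over finite sets are uniform. For a positive function $\varphi$, let $\Ent(\varphi)=\E[\varphi\log\varphi]-\E[\varphi]\log\E[\varphi]$.

\parhead{The base groups.}
The next lemma contains all that we need from coset complexes.

\begin{lemma}\label{lem:base}
There are an integer $r$ and a prime $p$, depending only on $k,t,\Delta$, such that each group $\Gamma_m=\SL_r(\F_p[x]/(x^{r+m}))$, $m\ge0$, has subgroups $K_a$ for $a\in\Z_k$ and $H_J$ for $|J|=t$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
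\item $K_a\subseteq H_J$ whenever $a\in J$. The reduction map $\pi:\Gamma_m\to\Gamma_0$ is onto, and it maps each $K_a$ and each $H_J$ isomorphically onto the subgroup of $\Gamma_0$ with the same name.
\item Let $P_aF(g)=\E_{h\in K_a}F(gh)$. Every $F:\Gamma_m\to[0,\Delta]$ with mean $\mu$ satisfies
\[
\sum_{a\in\Z_k}\Ent(\theta+P_aF)\le6t\mu\log\Delta .
\]
\end{enumerate}
\end{lemma}

A \emph{cloud of type $a$} is a left coset of $K_a$, so $P_a$ averages over the clouds of type $a$. We use property (2) through two consequences.

\begin{corollary}\label{cor:base}
For $F$ as in Lemma~\ref{lem:base} and any $\kappa\ge e^2$,
\begin{align}
\sum_a\E\big[P_aF\cdot\one\{P_aF>\kappa(\theta+\mu)\}\big]&\le\frac{12t\mu\log\Delta}{\log\kappa},\label{eq:heavy}\\
\sum_a\E\,|P_aF-\mu|&\le(\theta+\mu)\sqrt{12kt\log\Delta}.\label{eq:pinsker}
\end{align}
\end{corollary}

\begin{proof}
Let $\varphi=\theta+P_aF$, which has mean $\bar\varphi=\theta+\mu$. Then $\Ent(\varphi)=\E[\varphi\log(\varphi/\bar\varphi)-\varphi+\bar\varphi]$, and the integrand is nonnegative. Where $P_aF>\kappa\bar\varphi$, it is at least $\varphi(\log\kappa-1)\ge\frac12P_aF\log\kappa$. This gives \eqref{eq:heavy}. Pinsker's inequality gives $\E|\varphi-\bar\varphi|\le\sqrt{2\bar\varphi\Ent(\varphi)}$, and \eqref{eq:pinsker} follows by Cauchy--Schwarz over $a$.
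\end{proof}

\parhead{The graph.}
Fix a map $\tau:[d_R]\times[d_L]\to\Z_k$ and a positive integer $B$.

\begin{definition}[Typed lift]\label{def:lift}
The graph $Z_m$ has vertex classes
\[
L=[d_R]\times\Gamma_m\times[B],\qquad R=[d_L]\times\Gamma_m\times[B].
\]
For each $(i,j)\in[d_R]\times[d_L]$ and each cloud $u$ of type $\tau(i,j)$, it contains a perfect matching between $\{i\}\times u\times[B]\subseteq L$ and $\{j\}\times u\times[B]\subseteq R$. This matching is the \emph{gadget} $(i,j,u)$, and the gadget and its edges have type $\tau(i,j)$. The gadgets of $Z_0$ are chosen freely. For $m>0$, the gadget $(i,j,u)$ is copied from the gadget $(i,j,\pi(u))$ of $Z_0$ through the bijection $\pi:u\to\pi(u)$.
\end{definition}

A left vertex has one neighbor for each $j\in[d_L]$, and a right vertex has one for each $i\in[d_R]$. So $Z_m$ is simple and $(d_L,d_R)$-biregular, and $\gamma(S)=|S|/(B|\Gamma_m|)$.

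A \emph{fiber} is a set of $B$ vertices on one side that agree in their first two entries. A \emph{$J$-link} consists of all vertices over one left coset of $H_J$, together with the gadgets over that coset whose types lie in $J$. By Lemma~\ref{lem:base}(1), the $J$-links partition both the vertices and the edges with types in $J$. Each of them is isomorphic to a $J$-link of $Z_0$, by a map that preserves fibers and gadgets.

\parhead{The gadgets.}
Let $S\subseteq L$, and let $N_a(S)$ be its set of neighbors along edges of type $a$. The \emph{density} $\sigma(\omega)$ of a gadget $\omega$ is the fraction of its left vertices that lie in $S$. For $y\in R$, a set $\cA$ of gadgets, and a type $a$, define
\[
w_{\cA}(y)=\sum_{\omega\in\cA:\ y\in\omega}\sigma(\omega),\qquad
q_a(y)=1-\prod_{\omega\text{ of type }a:\ y\in\omega}(1-\sigma(\omega)).
\]
Both are constant on fibers. For a fixed set $S$ and independent random gadgets, $w_\cA(y)$ would be the expected number of edges from $S$ to $y$ in $\cA$, and $q_a(y)$ would be the probability that $y\in N_a(S)$. For any choice of gadgets,
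\begin{equation}\label{eq:mass}
\sum_{y\in R}w_\cA(y)=\#\{\text{edges at $S$ that lie in gadgets of }\cA\}\le d_L|S|.
\end{equation}
An \emph{$(\cA,\cA')$-collision} of $S$ is a path $x,y,x'$ with distinct $x,x'\in S$, whose first edge lies in a gadget of $\cA$ and whose second edge lies in a gadget of $\cA'$.

\begin{lemma}\label{lem:gadget}
For $B$ large enough, the gadgets of $Z_0$ can be chosen so that the following hold for every $m$, every $J$, and every nonempty $S\subseteq L$ in $Z_m$.
\begin{itemize}
\item \textbf{(few collisions)} Let $\cA,\cA'$ be sets of gadgets with types in $J$, and let $c\ge4$ be an integer. Every family of edge-disjoint $(\cA,\cA')$-collisions of $S$ has size at most
\[
(c+10)|S|+10\,\Delta^{13/c}\sum_{y\in R}w_\cA(y)\,w_{\cA'}(y).
\]
\item \textbf{(independence)} For every nonempty $A\subseteq J$,
\[
\sum_{\text{fibers }\Phi\subseteq R}\bigg|\,\Big|\Phi\cap\bigcap_{a\in A}N_a(S)\Big|-B\prod_{a\in A}q_a(\Phi)\bigg|\le4|S|\sqrt{d_L\log\frac{e|L|}{|S|}}.
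\]
\end{itemize}
The same choice satisfies both statements with $L$ and $R$ exchanged.
\end{lemma}

From now on we fix such a choice. It is a finite object that does not depend on $m$, so it can be built into the algorithm. The neighbor of $(i,g,z)$ with first entry $j$ is $(j,gh,z')$, where $h\in K_{\tau(i,j)}$ and $z'$ are read from a fixed table indexed by $(i,j,\pi(g),z)$. The same is true from the right. Since $|\Gamma_{m+1}|=p^{r^2-1}|\Gamma_m|$, the family $(Z_m)$ is explicit in the sense stated above. We drop the subscript $m$ for the rest of this section.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof-main}

In this subsection and the next, we assume $k\le d$ and take
\[
\tau(i,j)=i+j\bmod k .
\]
This choice treats the two sides alike, so it is enough to consider nonempty $S\subseteq L$. For $\rho\in\Z_k$, define
\[
F_\rho(g)=\frac1B\,\big|\{(i,z): (i,g,z)\in S,\ i\equiv\rho\}\big|\in[0,\Delta],\qquad\mu_\rho=\E F_\rho .
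\]
Then $\sum_\rho\mu_\rho=\gamma$, and so
\begin{equation}\label{eq:sum-mu}
\sum_\rho(\theta+\mu_\rho)\le\gamma+\Delta^{-2}.
\end{equation}
The gadgets of type $\rho+j$ at a right vertex $(j,g,z)$ are the gadgets $(i,j,gK_{\rho+j})$ with $i\equiv\rho$, and
\begin{equation}\label{eq:load}
\sum_{i\equiv\rho}\sigma(i,j,gK_{\rho+j})=P_{\rho+j}F_\rho(g).
\end{equation}

\begin{proposition}\label{prop:small}
For every $\kappa\ge e^2$ and every integer $c\ge4$,
\[
\frac{|N(S)|}{d_L|S|}\ge1-\frac{24\,t\log\Delta}{k\log\kappa}-\frac{2(c+10)k^2}{d}-20\,\kappa\,\Delta^{13/c}(\gamma+\Delta^{-2}).
\]
\end{proposition}

\begin{proof}
Call a gadget $(i,j,u)$ with $i\equiv\rho$ \emph{heavy} if $P_{\rho+j}F_\rho>\kappa(\theta+\mu_\rho)$ on $u$, and \emph{light} otherwise.

\parhead{Heavy gadgets.}
For fixed $\rho$, the sum $\rho+j$ takes each value in $\Z_k$ at most $2d_L/k$ times as $j$ ranges over $[d_L]$. By \eqref{eq:load} and \eqref{eq:heavy}, the number of edges at $S$ in heavy gadgets is
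\begin{align}
B|\Gamma|\sum_\rho\sum_{j\in[d_L]}\E\big[P_{\rho+j}F_\rho\cdot\one\{P_{\rho+j}F_\rho>\kappa(\theta+\mu_\rho)\}\big]
&\le B|\Gamma|\cdot\frac{2d_L}k\cdot\frac{12t\gamma\log\Delta}{\log\kappa}\notag\\
&=\frac{24\,t\log\Delta}{k\log\kappa}\,d_L|S|.\label{eq:heavy-edges}
\end{align}

\parhead{Collisions.}
At each right vertex, pair up the light edges coming from $S$, leaving at most one unpaired. This gives a family of edge-disjoint collisions; let $\nu$ be its size. The unpaired light edges have distinct right endpoints, so $|N(S)|$ is at least the number of light edges at $S$ minus $2\nu$.

Let $\cA_a$ be the set of light gadgets of type $a$, and write $w_a=w_{\cA_a}$. By \eqref{eq:load}, the definition of lightness, and \eqref{eq:sum-mu}, every $y\in R$ has $\sum_aw_a(y)\le\kappa(\gamma+\Delta^{-2})$. Any two types, equal or not, lie in a common set $J$. We may therefore apply Lemma~\ref{lem:gadget} to $(\cA_a,\cA_b)$ for each unordered pair $a,b$. Summing and using \eqref{eq:mass},
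\begin{align*}
\nu&\le k^2(c+10)|S|+10\,\Delta^{13/c}\sum_{y\in R}\Big(\sum_aw_a(y)\Big)^2\\
&\le k^2(c+10)|S|+10\,\kappa\,\Delta^{13/c}(\gamma+\Delta^{-2})\,d_L|S|.
\end{align*}
Together with \eqref{eq:heavy-edges}, this proves the proposition.
\end{proof}

To deduce Theorem~\ref{thm:main}, take $t=2$ and $k=\lceil d^{1/3}\rceil\ge3$. The numbers $\kappa$ and $c$ occur only in the analysis, so both parts concern the same graph.

For (a), take $\kappa=e^2\Delta^{1/3}$ and $c=39$. When $\gamma\le1/\Delta$, the three error terms are $O(1/k)$, $O(k^2/d)$ and $O(\Delta^{-1/3})$, each of which is $O(d^{-1/3})$.

For (b), take $\kappa=e^2$ and $c=4+\lceil\log\Delta\rceil$, so that $\Delta^{13/c}\le e^{13}$. The first two terms are $O(d^{-1/3}\log\Delta)$ and the third is $O(\gamma+\Delta^{-2})$. \qed

\subsection{Proof of Theorem~\ref{thm:profile}}

It suffices to prove the bound with $O(\eps)$ in place of $\eps$, since rescaling $\eps$ only changes $C$. Set
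\[
\ell=\log(1/\eps)+2,\qquad t=2\lceil4\ell\rceil,\qquad k=\lceil t^3\eps^{-4}\log\Delta\rceil .
\]
For $C$ large enough, the hypothesis gives $d\ge k^{2t+1}$. We keep the notation of Section~\ref{sec:proof-main}.

\parhead{Small sets.}
Suppose $\gamma\le\eps$. Proposition~\ref{prop:small} with $\kappa=e^2$ and $c=4+\lceil\log\Delta\rceil$ gives $|N(S)|\ge(1-O(\eps))\,d_L|S|$. This suffices because $d_L|S|=\gamma|R|\ge(1-e^{-\gamma})|R|$.

\parhead{Intermediate sets.}
Suppose $\eps\le\gamma\le\ell-1$. We show that
\begin{equation}\label{eq:middle}
|N(S)|\ge(1-e^{-\gamma}-4\eps^2)\,|R|,
\end{equation}
which suffices because $1-e^{-\gamma}\ge\eps/2$.

Let $w(y)$ be the sum of the densities of all gadgets at $y$. By \eqref{eq:load}, $w(j,g,z)=\sum_\rho P_{\rho+j}F_\rho(g)$. Then \eqref{eq:pinsker} and \eqref{eq:sum-mu} give
\begin{equation}\label{eq:balanced}
\E_{y\in R}|w(y)-\gamma|\le\frac2k\sum_\rho\sum_a\E|P_aF_\rho-\mu_\rho|\le2\ell\sqrt{\frac{12t\log\Delta}{k}}\le\eps^2 .
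\end{equation}
Call a right fiber $\Phi$ \emph{good} if $w(\Phi)\le\ell$. Since $\ell\ge\gamma+1$, at most an $\eps^2$ fraction of the fibers are not good.

Since $t$ is even, the Bonferroni inequalities give, for every fiber,
\begin{equation}\label{eq:bonf}
\frac{|\Phi\cap N(S)|}B\ge\sum_{\substack{A\subseteq\Z_k\\1\le|A|\le t}}(-1)^{|A|+1}\,\frac{|\Phi\cap\bigcap_{a\in A}N_a(S)|}B .
\end{equation}
Replace each fraction on the right by $\prod_{a\in A}q_a(\Phi)$. There are at most $k^t$ sets $A$, each contained in some $J$, and $|L|/|S|=d_R/\gamma\le\Delta/\eps$. By the independence property, the total absolute error of these replacements, averaged over all fibers, is at most
\[
k^t\cdot4\gamma\sqrt{\frac{\log(e\Delta/\eps)}{d_L}}\le4\ell\sqrt{\frac{2\ell\log\Delta}{k}}\le\eps^2 .
\]

After the replacement, the right side of \eqref{eq:bonf} is the truncated inclusion--exclusion sum for independent events of probabilities $q_a=q_a(\Phi)$. Adding the terms with $|A|=t+1$ would make it an upper bound on the probability of their union. We have $\prod_a(1-q_a)\le e^{-w(\Phi)}$ and $\sum_aq_a\le w(\Phi)$, so the truncated sum is at least
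\[
1-\prod_a(1-q_a)-\sum_{|A|=t+1}\prod_{a\in A}q_a\ \ge\ 1-e^{-w(\Phi)}-\frac{w(\Phi)^{t+1}}{(t+1)!}.
\]
For a good fiber the last term is at most $(e\ell/(t+1))^{t+1}\le e^{-t}\le\eps^2$. Also $e^{-w(\Phi)}\le e^{-\gamma}+|w(\Phi)-\gamma|$. Now sum over the good fibers. Relative to $1-e^{-\gamma}$, we lose at most $\eps^2$ from each of four sources: the omitted fibers, the replacement, the truncation, and \eqref{eq:balanced}. This proves \eqref{eq:middle}.

\parhead{Large sets.}
If $\gamma>\ell-1$, choose $S'\subseteq S$ with $\ell-2\le\gamma(S')\le\ell-1$. Since $\ell-2=\log(1/\eps)\ge\eps$, we can apply \eqref{eq:middle} to $S'$, and $|N(S)|\ge|N(S')|\ge(1-\eps-4\eps^2)|R|$. \qed

\subsection{Proof of Theorem~\ref{thm:edge}}

Take $d_L=d_R=k=d$, $t=\lceil d^{1/3}\rceil$ and $\tau(i,j)=j$, identifying $[d]$ with $\Z_d$. Each left vertex now has one edge of each type, and all edges at a right vertex $(j,g,z)$ have type $j$. For $d\ge16$ we have $t^2\le d\le t^3$.

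\parhead{Heavy clouds.}
Let $F(g)$ be the number of vertices of $S$ over $g$, divided by $B$. Then $0\le F\le d$ and $\mu=\E F=d|S|/|L|\le\theta$. Call a cloud of type $j$ \emph{heavy} if $P_jF>d^{-2}$ on it. With $\kappa=d/2\ge e^2$ we have $\kappa(\theta+\mu)\le d^{-2}$. By \eqref{eq:heavy}, the number of edges at $S$ in gadgets over heavy clouds is
\[
B|\Gamma|\sum_j\E\big[P_jF\cdot\one\{P_jF>d^{-2}\}\big]\le24t|S|.
\]

Let $T'$ consist of the vertices $(j,g,z)\in T\cap N(S)$ for which $gK_j$ is not heavy. Every edge from $S$ to $T$ not yet counted ends in $T'$. Over a cloud $u$ of type $j$ that is not heavy, $S$ has at most $d^{-2}B|u|$ vertices, each with one edge of type $j$. So $T'$ has density at most $d^{-2}$ on the right side of every gadget.

\parhead{Collisions of $T'$.}
For a set $J$, let $T'_J=\{(j,g,z)\in T':j\in J\}$. Apply Lemma~\ref{lem:gadget} to $T'_J$ with the sides exchanged, with $c=39$, and with $\cA=\cA'$ the set of all gadgets whose types lie in $J$. Each $x\in L$ has $w_\cA(x)\le td^{-2}$, and $\sum_xw_\cA(x)\le d|T'_J|$. Hence a family of edge-disjoint collisions of $T'_J$ has size at most
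\begin{equation}\label{eq:edge-coll}
49|T'_J|+10\,td^{-2/3}|T'_J|\le59|T'_J|.
\end{equation}

\parhead{Averaging over $J$.}
At each $x\in S$, split the edges to $T'$ into bundles of exactly $t$ edges, with fewer than $t$ edges left over. Let $b$ be the total number of bundles. Choose $J$ uniformly at random, and let $X$ be the number of edges of a fixed bundle whose types lie in $J$. The edges of a bundle have distinct types, and $\one\{X\ge2\}\ge\binom X2-2\binom X3$. Therefore
\[
\Pr[X\ge2]\ge\frac{\binom t2^2}{\binom d2}\Big(1-\frac{2(t-2)^2}{3(d-2)}\Big)\ge\frac{t^4}{24d^2}.
\]
Each bundle with $X\ge2$ contains a collision of $T'_J$, and collisions from different bundles are edge-disjoint. Taking expectations in \eqref{eq:edge-coll} gives $b\,t^4/(24d^2)\le59(t/d)|T'|$. Since $t^3\ge d$, we get $b\le1416|T|$. In total, at most $24t|S|+t|S|+1416\,t|T|$ edges join $S$ to $T$. \qed

%=====================================================================
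\section{Random gadgets on links}\label{sec:gadgets}

In this section we prove Lemma~\ref{lem:gadget}. Choose the gadgets of $Z_0$ to be independent uniformly random perfect matchings.

\parhead{Reduction to one link.}
It is enough to prove both properties inside each $J$-link of $Z_0$, with $L$ and $R$ replaced by the two sides of the link. For the collision bound, this is because each collision lies in a single $J$-link and the bound is additive over links.

For independence, let $n_0$ be the number of left vertices of a $J$-link. Let $s_1,s_2,\dots$ be the sizes of the nonempty intersections of $S$ with the $J$-links of $Z_m$; the other links contribute nothing. There are at most $|L|/n_0$ such intersections, and $x\mapsto\sqrt{\log(ex)}$ is concave on $[1,\infty)$. Jensen's inequality with weights $s_i/|S|$ gives
\[
\sum_is_i\sqrt{\log(en_0/s_i)}\le|S|\sqrt{\log(e|L|/|S|)},
\]
as required.

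The numbers of links, fibers and gadgets of $Z_0$ do not depend on $B$. Neither does the number of choices of $\cA$, $\cA'$ and $A$, and the collision bound is trivial for $c\ge\Delta$. So we may fix a link, a side (say the left), and $\cA,\cA',A,c$, and show that the probability that some $S$ violates the bound tends to $0$ as $B\to\infty$. Below, all vertices and gadgets belong to this link.

\subsection{Few collisions}

A set $S$ may have very different densities in different clouds, so the union bound has to be weighted. We use a $1/c$ power of the probability of each edge to pay for the choice of its endpoint in $S$.

Call $(y,\omega,\omega')$ a \emph{site} if $\omega\in\cA$ and $\omega'\in\cA'$ are distinct gadgets containing the right vertex $y$. Define
\[
M(S)=\sum_{\text{sites }(y,\omega,\omega')}\big(\sigma(\omega)\sigma(\omega')\big)^{1-1/c},\qquad\alpha=e^2(e\Delta)^{1/c}.
\]

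\begin{claim}\label{claim:coll}
With probability tending to $1$ as $B\to\infty$, no set $S$ has more than $c|S|+\alpha M(S)$ edge-disjoint $(\cA,\cA')$-collisions.
\end{claim}

\begin{proof}
Suppose that some set violates the bound, and take a minimal one $S$, with a family of $\nu>c|S|+\alpha M(S)$ collisions. Then $S$ is nonempty, and each $x\in S$ is an endpoint of at least $c$ of these collisions. Otherwise, since $M$ is monotone, deleting $x$ and its collisions would leave a smaller violating set.

The \emph{profile} of $S$ lists its number of vertices in each fiber. It determines $s=|S|$, all densities $\sigma(\omega)$, the number $M=M(S)$, and the weights
\[
Q(x)=\sum_{\omega\ni x}\sigma(\omega)
\]
of all left vertices $x$ of the link. The sum of these weights is the number of edges at $S$, so it is at most $\Delta s$.

Record the family of collisions as a set $\Sigma$ of $\nu$ sites. By edge-disjointness, no pair $(y,\omega)$ is used twice. Each $x\in S$ meets at least $c$ edges of the family, and each of these lies in a gadget of density at most $\min\{1,Q(x)\}$. Hence
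\begin{equation}\label{eq:pay}
\prod_{(y,\omega,\omega')\in\Sigma}\big(\sigma(\omega)\sigma(\omega')\big)^{1/c}\le\prod_{x\in S}Q(x).
\end{equation}

Now fix a profile and an integer $\nu>cs+\alpha M$. Fix a set $S$ with this profile, and a set $\Sigma$ of $\nu$ sites that uses no pair twice and satisfies \eqref{eq:pay}. In a random gadget $\omega$, any $l$ given right vertices are all matched into $S$ with probability at most $\sigma(\omega)^l$. Since the gadgets are independent, the probability that $\Sigma$ records a family of collisions of $S$ is at most
\[
\prod_{\Sigma}\sigma(\omega)\sigma(\omega')\le\prod_{x\in S}Q(x)\cdot\prod_{\Sigma}\big(\sigma(\omega)\sigma(\omega')\big)^{1-1/c}.
\]
Summing over $S$ and $\Sigma$, and using $s\le\nu/c$, the probability of a minimal violation with this profile and this $\nu$ is at most
\begin{equation}\label{eq:union}
\frac{(\Delta s)^s}{s!}\cdot\frac{M^\nu}{\nu!}\le(e\Delta)^{\nu/c}\Big(\frac{eM}\nu\Big)^\nu=\Big(\frac{\alpha M}{e\nu}\Big)^\nu\le e^{-\nu}.
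\end{equation}

Let $f$ be the number of fibers in the link. For each $\nu$ there are at most $(\nu+1)^f$ profiles with $s\le\nu$, and $\sum_\nu(\nu+1)^fe^{-\nu}$ converges. Moreover, every density is at most $\min\{1,\nu/B\}$ and $1-1/c\ge3/4$, so $M\le fB\Delta^2(\nu/B)^{3/2}$. For each fixed $\nu$, the bound $(\alpha M/e\nu)^\nu$ in \eqref{eq:union} therefore tends to $0$ as $B\to\infty$. The claim follows by dominated convergence.
\end{proof}

It remains to estimate $M(S)$. For $\xi\in[0,1]$ we have
\[
\xi^{1-1/c}\le\Delta^{12/c}\,\xi+\Delta^{-3}\sqrt\xi .
\]
Indeed, the first term suffices when $\xi\ge\Delta^{-12}$, and otherwise $\xi^{1-1/c}\le\xi^{3/4}\le\Delta^{-3}\sqrt\xi$. A right vertex lies in at most $\Delta$ gadgets, so Cauchy--Schwarz and \eqref{eq:mass} give
\[
\sum_{\text{sites}}\sqrt{\sigma(\omega)\sigma(\omega')}\le\sum_y\Big(\sum_{\omega\ni y}\sqrt{\sigma(\omega)}\Big)^2\le\Delta\sum_y\sum_{\omega\ni y}\sigma(\omega)\le\Delta^2|S|.
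\]
Thus $M(S)\le\Delta^{12/c}\sum_yw_\cA(y)w_{\cA'}(y)+|S|/\Delta$. Since $\alpha\le e^{9/4}\Delta^{1/c}\le10\Delta^{1/c}$, Claim~\ref{claim:coll} gives the collision bound of Lemma~\ref{lem:gadget}.

\subsection{Independence}

Fix a set $S$ of size $s\ge1$ and a sign $\chi_\Phi\in\{\pm1\}$ for each right fiber, and let
\[
Y=\sum_\Phi\chi_\Phi\,\Big|\Phi\cap\bigcap_{a\in A}N_a(S)\Big|.
\]
The gadgets at a right vertex are independent, so $\E Y=B\sum_\Phi\chi_\Phi\prod_{a\in A}q_a(\Phi)$.

The variable $Y$ is determined by the right endpoints of the at most $d_Ls$ edges at $S$. Reveal these endpoints one at a time. If $y$ and $y'$ are two possible values of the next endpoint, then exchanging $y$ and $y'$ in the current gadget is a bijection between the corresponding completions. This exchange affects membership in the sets $N_a(S)$ only for $y$ and $y'$, so it changes $Y$ by at most $2$. The Doob martingale of $Y$ therefore has increments bounded by $2$, and Azuma's inequality gives
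\[
\Pr\Big[Y-\E Y>4s\sqrt{d_L\log(en_0/s)}\Big]\le(en_0/s)^{-2s}.
\]
There are at most $(en_0/s)^s$ sets of size $s$ and at most $2^f$ choices of signs. The probability of any violation is thus at most $2^f\sum_{s=1}^{n_0}(s/(en_0))^s$. Each summand is at most $e^{-s}$ and tends to $0$ as $B\to\infty$, so the sum tends to $0$. Maximizing over the signs gives the independence property in the link, which completes the proof of Lemma~\ref{lem:gadget}. \qed

%=====================================================================
\section{Coset complexes and an entropy inequality}\label{sec:base}

\parhead{Notation.}
Let $r\ge3$, let $p$ be prime, and let $\Gamma=\Gamma_m=\SL_r(\F_p[x]/(x^{r+m}))$. For $i\ne j$, let $e_{ij}(u)$ be the elementary matrix with entry $u$ in position $(i,j)$. With indices modulo $r$, define
\[
U_s=\{e_{s,s+1}(u_0+u_1x):u_0,u_1\in\F_p\}\quad(s\in[r]),\qquad G_I=\langle U_s:s\notin I\rangle\quad(I\subseteq[r]).
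\]
Let $\Pi_I$ be the orthogonal projection on $L^2(\Gamma)$ given by $\Pi_IF(g)=\E_{h\in G_I}F(gh)$. It plays the role of conditioning on the coordinates in $I$. If $I\subseteq I'$, then $G_{I'}\subseteq G_I$ and $\Pi_I\Pi_{I'}=\Pi_{I'}\Pi_I=\Pi_I$.

The following facts are essentially known from \cite{KO18,DD19,GLL22}. Section~\ref{sec:KO} proves them in the form we need.

\begin{theorem}\label{thm:KO}
For every $m\ge0$:
\begin{enumerate}[label=(\arabic*)]
\item $G_\varnothing=\Gamma$;
\item if $I\ne\varnothing$, then all entries of all matrices in $G_I$ have degree less than $r$;
\item $\|\Pi_I\Pi_{I'}-\Pi_{I\cap I'}\|\le\lambda:=24r^2/\sqrt p$ for all $I,I'\subseteq[r]$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Lemma~\ref{lem:base}: an approximate Shearer inequality}

Let $r=\binom kt\ge3$, and list the $t$-element sets of types as $J_1,\dots,J_r$. Choose $p$ so large that $\lambda\le\theta/(r\Delta)$. Define
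\[
I_a=\{s\in[r]:a\in J_s\},\qquad K_a=G_{I_a},\qquad H_{J_s}=G_{\{s\}}.
\]
If $a\in J_s$, then $s\in I_a$, and so $K_a\subseteq H_{J_s}$. Reduction modulo $x^r$ maps each $U_s$ onto its counterpart in $\Gamma_0$, and hence does the same for each $G_I$, including $G_\varnothing=\Gamma$. For $I\neq\varnothing$ it is injective on $G_I$ by Theorem~\ref{thm:KO}(2). This proves property (1).

For property (2), let $F:\Gamma\to[0,\Delta]$ have mean $\mu$. Put $\varphi=\theta+F$, $\varphi_I=\Pi_I\varphi$, and $\mathcal E(I)=\Ent(\varphi_I)$. On a product space, $\mathcal E$ would be supermodular. Here it is nearly so, and the shift by $\theta$ keeps the error proportional to $\mu$.

\begin{claim}\label{claim:super}
For all $I,I'\subseteq[r]$, we have $\mathcal E(I)+\mathcal E(I')\le\mathcal E(I\cup I')+\mathcal E(I\cap I')+\mu/r$.
\end{claim}

\begin{proof}
Write $\varphi_\cup=\varphi_{I\cup I'}$ and $\varphi_\cap=\varphi_{I\cap I'}$. For $X\subseteq I\cup I'$, the function $\log\varphi_X$ is fixed by $\Pi_X$, and $\Pi_X\varphi_\cup=\varphi_X$. So $\E[\varphi_X\log\varphi_X]=\E[\varphi_\cup\log\varphi_X]$. All the functions $\varphi_X$ have the same mean. Using $\log z\le z-1$, we get
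\[
\mathcal E(I)+\mathcal E(I')-\mathcal E(I\cup I')-\mathcal E(I\cap I')
=\E\Big[\varphi_\cup\log\frac{\varphi_I\varphi_{I'}}{\varphi_\cup\varphi_\cap}\Big]
\le\E\Big[\frac{\varphi_I\varphi_{I'}}{\varphi_\cap}\Big]-\E\varphi .
\]
Let $\psi=(\varphi-\varphi_\cap)/\sqrt{\varphi_\cap}$. The function $\varphi_\cap$ is invariant under $G_{I\cap I'}$, which contains $G_I$ and $G_{I'}$. Hence $\Pi_I\psi=(\varphi_I-\varphi_\cap)/\sqrt{\varphi_\cap}$, the same holds for $I'$, and $\Pi_{I\cap I'}\psi=0$. By Theorem~\ref{thm:KO}(3),
\[
\E\Big[\frac{\varphi_I\varphi_{I'}}{\varphi_\cap}\Big]-\E\varphi=\langle\Pi_I\psi,\Pi_{I'}\psi\rangle\le\lambda\|\psi\|^2 .
\]
Finally $\varphi_\cap\ge\theta$, so $\|\psi\|^2\le\|F-\Pi_{I\cap I'}F\|^2/\theta\le\E[F^2]/\theta\le\Delta\mu/\theta$. The claim follows from the choice of $p$.
\end{proof}

We now follow the chain-rule proof of Shearer's inequality. For $s\in I_a$, Claim~\ref{claim:super} applied to $I_a\cap[s]$ and $[s-1]$ gives
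\[
\mathcal E(I_a\cap[s])-\mathcal E(I_a\cap[s-1])\le\mathcal E([s])-\mathcal E([s-1])+\mu/r .
\]
Sum this over $s\in I_a$ and then over $a$. Each $s$ lies in exactly $t$ of the sets $I_a$, we have $\mathcal E(\varnothing)=0$ by Theorem~\ref{thm:KO}(1), and $\varphi_{[r]}=\varphi$. Therefore
\[
\sum_a\Ent(\theta+P_aF)=\sum_a\mathcal E(I_a)\le t\,(\Ent(\varphi)+\mu).
\]
The expression $\E[\varphi\log(\varphi/z)-\varphi+z]$ is minimized over $z>0$ at $z=\E\varphi$, where it equals $\Ent(\varphi)$. Taking $z=\theta$ and using $\theta\log(1+F/\theta)\le F$, we obtain
\[
\Ent(\varphi)\le\E\big[(\theta+F)\log(1+F/\theta)-F\big]\le\E\big[F\log(1+F/\theta)\big]\le\mu\log(1+\Delta^4).
\]
Since $1+\log(1+\Delta^4)\le6\log\Delta$ for $\Delta\ge2$, property (2) follows. \qed

\subsection{Proof of Theorem~\ref{thm:KO}}\label{sec:KO}

We use the identity $[e_{ij}(u),e_{jl}(v)]=e_{il}(uv)$ for distinct $i,j,l$. Part (3) uses the method of angles between invariant subspaces from \cite{DJ02,EJ10}.

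\parhead{Generation.}
Repeated commutators with the matrices $e_{j,j+1}(1)$ show that $G_\varnothing$ contains $e_{ij}(u_0+u_1x)$ for all $i\ne j$. Since $r\ge3$, the identity $[e_{il}(u),e_{lj}(x)]=e_{ij}(ux)$ then gives all elementary matrices. These generate $\SL_r$ over the local ring $\F_p[x]/(x^{r+m})$. This proves (1).

\parhead{Bounded subgroups.}
By cyclic symmetry, assume $r\in I$. Each generator of $G_I$ is then upper unitriangular, with $(i,j)$ entry of degree at most $j-i$. This property is preserved under products, which proves (2).

\parhead{Two subgroups.}
Let $\Gamma$ act on complex functions by right translation. For $X\subseteq[r]$, let $W_X=\Pi_{[r]\setminus X}$, the projection onto the functions fixed by all $U_s$ with $s\in X$. Write $W_s=W_{\{s\}}$ and $\delta=p^{-1/2}$. We claim that
\begin{equation}\label{eq:angle}
\|W_sW_{s'}-W_{\{s,s'\}}\|\le\delta\qquad\text{for }s\ne s'.
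\end{equation}
If $s'\ne s\pm1$, the two subgroups commute and the left side is zero. By taking adjoints we may therefore assume $s'=s+1$.

The commutators $e_{s,s+2}(uv)$, with $u,v$ of degree at most one, generate a central subgroup of $\langle U_s,U_{s+1}\rangle$. Decompose the space according to the characters $\chi$ of this central subgroup. Where $\chi$ is trivial, the actions of $U_s$ and $U_{s+1}$ commute, and the difference in \eqref{eq:angle} vanishes.

Where $\chi$ is nontrivial, $W_{\{s,s+1\}}=0$. Conjugating by $e_{s,s+1}(u)$ shows that on this subspace
\[
W_s\,e_{s+1,s+2}(v)\,W_s=\chi\big(e_{s,s+2}(uv)\big)\cdot W_s\,e_{s+1,s+2}(v)\,W_s .
\]
So this operator is zero unless $\chi(e_{s,s+2}(uv))=1$ for all $u$. The polynomials $v$ with this property form a proper subgroup, and hence make up at most a $1/p$ fraction of all $v$. Averaging over $v$ gives $\|W_sW_{s+1}\|^2=\|W_sW_{s+1}W_s\|\le1/p$ on this subspace. This proves \eqref{eq:angle}.

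\parhead{Many subgroups.}
The norm in (3) is always at most $1$, so we may assume $r\delta\le\frac12$. Put $\overline W_s=\Id-W_s$. From \eqref{eq:angle} we obtain, for $s\ne s'$ and every real function $F$,
\begin{equation}\label{eq:two}
\|W_sW_{s'}-W_{s'}W_s\|\le2\delta,\qquad
\langle\overline W_sF,\overline W_{s'}F\rangle\ge-\delta\,\|\overline W_sF\|\,\|\overline W_{s'}F\| .
\end{equation}
For the second inequality, use Jordan's lemma to split the space orthogonally into irreducible blocks of dimension one or two that are invariant under both projections. A one-dimensional block contributes a nonnegative amount. In a two-dimensional block, the ranges of $W_s$ and $W_{s'}$ are distinct lines whose angle has cosine at most $\delta$, and the same holds for their orthogonal complements. Summing over blocks by Cauchy--Schwarz gives the inequality.

Fix $X\subseteq[r]$ and let $D=\sum_{s\in X}\overline W_s$. Its kernel is the range of $W_X$. By \eqref{eq:two},
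\[
\|DF\|^2\ge(1-r\delta)\sum_{s\in X}\|\overline W_sF\|^2\ge\tfrac12\langle F,DF\rangle,
\]
so every nonzero eigenvalue of $D$ is at least $\frac12$.

Let $V$ be any product of at most $2r$ projections $W_s$ with $s\in X$, in which every $s\in X$ appears. Moving $\overline W_s$ to the right until it meets a factor $W_s$ shows, by \eqref{eq:two}, that $\|\overline W_sV\|\le4r\delta$ for each $s\in X$. Since $W_XV=W_X$,
\begin{equation}\label{eq:product}
\|V-W_X\|=\|(\Id-W_X)V\|\le2\|DV\|\le8r^2\delta .
\end{equation}
Finally, let $V_1=\prod_{s\notin I}W_s$ and $V_2=\prod_{s\notin I'}W_s$, in any order. By \eqref{eq:product}, the operators $V_1$, $V_2$ and $V_1V_2$ are within $8r^2\delta$ of $\Pi_I$, $\Pi_{I'}$ and $\Pi_{I\cap I'}$ respectively. All of these are contractions, so $\|\Pi_I\Pi_{I'}-\Pi_{I\cap I'}\|\le24r^2\delta$. \qed

%=====================================================================
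%=====================================================================
\appendix
\section{Free group action}\label{app:action}

The quantum LDPC codes of \cite{LH22} require two-sided lossless expanders on which a group of linear size acts freely. Such graphs were first constructed in \cite{HLMRZ25}. Ours have the same symmetry, now with degrees polynomial in $1/\eps$.

\begin{proposition}
The group $\Lambda_m=\ker(\pi:\Gamma_m\to\Gamma_0)$ acts freely on the vertices and edges of $Z_m$, preserving the two sides. The number of vertex orbits does not depend on $m$.
\end{proposition}

\begin{proof}
Let $g_0\in\Lambda_m$ act on both sides by $(i,g,z)\mapsto(i,g_0g,z)$. This action is free on vertices. The neighbor of $(i,g,z)\in L$ with first entry $j$ is $(j,gh,z')$, where $h$ and $z'$ depend only on $(i,j,\pi(g),z)$. Since $\pi(g_0g)=\pi(g)$, the corresponding neighbor of $(i,g_0g,z)$ is $(j,g_0gh,z')$, so edges are mapped to edges. An element that fixes an edge fixes its left endpoint, so the action on edges is also free. Finally, $\Lambda_m$ has index $|\Gamma_0|$ in $\Gamma_m$, so there are $(d_L+d_R)B|\Gamma_0|$ vertex orbits.
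\end{proof}

\end{document}
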